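\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Eg}[Thm]{Example}

\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Poly{\mathrm{Poly}}
\def\MPoly{\mathrm{MPoly}}
\def\lcm{\mathrm{lcm}}

\begin{document}

\title[Isospectral polynomials]{On isospectral polynomials and the product of their multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short and elementary proof of G.-R.~Zhang's theorem on the non-injective locus of the multiplier spectrum morphism for polynomials. The theorem says that in a one-parameter family of isospectral pairs, suitable iterates are either equivalent or related by Ritt moves. Our proof uses only the product of the non-zero multipliers of each iterate. It shows that the first alternative always holds, and it applies to a single pair of polynomials that are not postcritically finite. We also recover the generic injectivity of the multiplier spectrum morphism.
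\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this article is the relation between two complex polynomials whose periodic points have the same multipliers.

\subsection{The multiplier spectrum morphism on polynomials}
Fix $d\geq2$. We write $\Poly^d$ for the space of polynomials of degree $d$, and $\MPoly^d$ for its quotient by affine conjugacy. For $f\in\Poly^d(\C)$ and $n\geq1$, let $S_n(f)$ be the multiset of the \emph{multipliers} $(f^{\circ n})'(z)$, where $z$ runs over the roots of $f^{\circ n}(z)-z$ with multiplicity. Two polynomials $f$ and $g$ are \emph{isospectral} if $S_n(f)=S_n(g)$ for every $n$. By the Noetherian property, finitely many $n$ suffice to test this. The symmetric functions of the corresponding multipliers define the \emph{multiplier spectrum morphism} $\tilde\tau_d$ on $\MPoly^d$, whose fibers are the isospectrality classes.

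McMullen \cite{McM87} proved that these fibers are finite. They need not be single points. If $f=Q\circ P$, then $P\circ Q$ is called an \emph{elementary transformation} of $f$, and it is isospectral to $f$ \cite[Lemma~2.1]{Pak19}. Maps joined by a chain of elementary transformations are called \emph{equivalent}, written $f\sim g$. A question of Pakovich, turned into a conjecture by Ji and Xie \cite{JX23}, predicts that isospectral polynomials are always equivalent.

We call a point \emph{wandering} if its forward orbit is infinite. A polynomial is \emph{postcritically finite} (PCF) if it has no wandering critical point. A \emph{family} over a curve $C$ is a morphism $C\to\Poly^d$. It is \emph{non-isotrivial} if the induced map to $\MPoly^d$ is not constant.

\subsection{Statement of the main results}
\subsubsection*{The non-injective locus}
Zhang obtained the following description of the curves of isospectral pairs.

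\begin{Thm}[{Zhang \cite[Theorem~1.10]{Zha25}}]\label{zhang}
Let $\phi_1,\phi_2:C\to\Poly^d$ be non-isotrivial families over an irreducible affine curve, all defined over $\overline{\Q}$. Suppose that $\phi_1(t)$ and $\phi_2(t)$ are isospectral and not conjugate for all but finitely many $t\in C(\C)$. Then all but finitely many $t\in C(\C)$ satisfy one of the following:
\begin{enumerate}[(1)]
\item $\phi_1(t)^{\circ N}\sim\phi_2(t)^{\circ N}$ for some $N\geq1$;
\item $\phi_j(t)^{\circ N}\sim z^lV(z^{k_j})^{k/k_j}$ for $j=1,2$, where $V$ is a non-constant polynomial with $V(0)\neq0$, and $N,k_1,k_2,l$ are positive integers with $k_1\neq k_2$, $k=\lcm(k_1,k_2)$, $\gcd(d,k)=1$ and $l\equiv1\pmod k$.
\end{enumerate}
\end{Thm}

The proof in \cite{Zha25} rests on two substantial theories. The entanglement theorem of Favre and Gauthier \cite[Theorem~B]{FG22}, which depends on arithmetic equidistribution, produces semi-conjugacies. Pakovich's theory of orbifolds and generalized Latt\`es maps then classifies them. More recently, Ji, Xie and Zhang \cite{JXZ26} obtained semi-conjugacies, up to complex conjugation, from an equality of Lyapunov exponents. Their result concerns polynomials over $\overline{\Q}$ with disconnected Julia sets, and it depends on a transcendence theorem for B\"ottcher coordinates.

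We need none of these results. We prove directly a statement about one pair of polynomials.

\begin{Thm}\label{pair}
Let $f,g\in\Poly^d(\C)$ be isospectral, with $f$ not PCF. Then there are $N\geq1$ and $P,Q\in\C[z]$ such that
\begin{equation}\label{PQ}
f^{\circ N}=Q\circ P\quad\text{and}\quad g^{\circ N}=P\circ Q.
\end{equation}
\end{Thm}

The statement for families follows by specialization.

\begin{Thm}\label{family}
Let $\phi_1,\phi_2:C\to\Poly^d$ be families over an irreducible complex algebraic curve, with $\phi_1$ non-isotrivial. Suppose that $\phi_1(t)$ and $\phi_2(t)$ are isospectral for all but finitely many $t$. Then there is $N\geq1$ such that, for every $t\in C(\C)$, the polynomial $\phi_2(t)^{\circ N}$ is an elementary transformation of $\phi_1(t)^{\circ N}$.
\end{Thm}

\begin{Rem}
Theorem~\ref{family} contains Theorem~\ref{zhang}, since it gives alternative (1) at every parameter. Thus alternative (2) can be dropped, as was asked in \cite[\S~5.2]{Zha25}. Also, \eqref{PQ} makes the graph of $P$ periodic under $(f,g)$, so the two polynomials are intertwined in the sense of \cite[Theorem~1.9]{Zha25}.
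\end{Rem}

The proof of Theorem~\ref{pair} has three steps. First, the product of the non-zero members of $S_n(f)$ determines $\prod_c(f^{\circ n}(c)-c)$ up to a factor from a fixed finite set, where $c$ runs over the wandering critical points. Second, the resulting relation between the critical orbits of $f$ and $g$ extends to the Zariski closure of their joint orbit. A projection of this closure is a periodic curve, and on that curve the two products have the same zeros. Third, the curve is parametrized by polynomials, and the equality of the zeros forces two of their degrees to differ only at primes dividing $d$. This gives \eqref{PQ}. The tools are B\"ottcher's theorem, the Riemann--Hurwitz formula, and basic facts about finite morphisms and dimensions of fibers.

Several of the ideas have precedents. Computing products of multipliers as resultants is classical; see for instance \cite{MV95}. Our formula is an exact counterpart, at period $n$, of Przytycki's formula for the Lyapunov exponent \cite{Prz85}, which is the starting point of \cite{JXZ26}. The comparison of zeros plays the role that counting superattracting cycles plays in \cite{JX23,Zha25}. Grouping the coordinates of an invariant variety by algebraic dependence comes from Medvedev and Scanlon \cite{MS14}.

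\subsubsection*{Generic injectivity and equivalence}
Theorem~\ref{pair} also gives a quick proof of the following result, due to Ji and Xie \cite{JX23} and independently to Huguin \cite{Hug24}. Other approaches are in \cite{Zha25,JXZ26,Zha26}.

\begin{Cor}\label{geninj}
The morphism $\tilde\tau_d$ is generically injective: it is an isomorphism above a dense Zariski open subset of the closure of its image.
\end{Cor}

Finally, if one is willing to quote the classification of invariant curves, then the iterate can be removed. This proves the conjecture recalled above for all non-PCF polynomials.

\begin{Thm}\label{equiv}
If $f,g\in\Poly^d(\C)$ are isospectral and $f$ is not PCF, then $f\sim g$.
\end{Thm}

\subsection{Organization of the article}
In \S~\ref{Sprelim} we prove three lemmas on semi-conjugacies. In \S~\ref{Siso} we prove Theorems~\ref{pair} and~\ref{family}, and with them Theorem~\ref{zhang}. The last part, \S~\ref{Sfurther}, is not needed for these theorems. It contains the proofs of Corollary~\ref{geninj} and Theorem~\ref{equiv}.

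\section{Invariant curves and semi-conjugacies}\label{Sprelim}
Let $R$ and $f$ be polynomials of degree $d\geq2$. A \emph{semi-conjugacy} from $R$ to $f$ is a non-constant polynomial $A$ with $A\circ R=f\circ A$. Our first lemma is standard; compare \cite[Lemma~2.5]{JXZ26}.

\begin{Lem}\label{param}
Let $f_1,\dots,f_r\in\Poly^d(\C)$, with $f_1$ not PCF. Let $\Gamma\subseteq\A^r$ be a closed irreducible curve which is mapped into itself by $(f_1,\dots,f_r)$, and on which no coordinate is constant. Then there are $R\in\Poly^d(\C)$ and semi-conjugacies $A_l$ from $R$ to $f_l$ such that $(A_1,\dots,A_r)$ maps $\C$ onto $\Gamma$.
\end{Lem}
\begin{proof}
Let $\widehat\Gamma$ be the smooth projective model of $\Gamma$, and let $\gamma$ be its genus. The coordinates give maps $A_l:\widehat\Gamma\to\P^1$, and $(f_1,\dots,f_r)$ induces a self-map $R$ of $\widehat\Gamma$ with $A_l\circ R=f_l\circ A_l$. In particular $\deg R=d$. Let $\Sigma$ be the finite non-empty set of points where some $A_l$ has a pole. As $R^{-1}(\Sigma)=\Sigma$, the map $R$ permutes $\Sigma$ and is totally ramified at each of its points. By the Riemann--Hurwitz formula, $R$ has $(d-1)(2-2\gamma)$ critical points with multiplicity. Hence $\gamma=0$ and $\#\Sigma\leq2$.

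If $\#\Sigma=2$, then all iterates of $R$ are unramified outside $\Sigma$. Since $f_1^{\circ n}\circ A_1=A_1\circ R^{\circ n}$, every critical value of every $f_1^{\circ n}$ is then a critical value of $A_1$ or a point of $A_1(\Sigma)$. This would make $f_1$ PCF. So $\#\Sigma=1$, and we identify the normalization $\widehat\Gamma\setminus\Sigma$ of $\Gamma$ with $\C$. Then $R$ and the $A_l$ are polynomials.
\end{proof}

By B\"ottcher's theorem \cite[\S~9]{Mil06}, each $R\in\Poly^d(\C)$ has a conformal germ $\beta_R$ fixing $\infty$ with $\beta_R\circ R=\beta_R^d$. For a root of unity $\zeta$ and large $|z|$, put $\sigma_\zeta(z)=\beta_R^{-1}(\zeta\beta_R(z))$. Distinct $\zeta$ give distinct points, and
\begin{equation}\label{rot}
R\circ\sigma_\zeta=\sigma_{\zeta^d}\circ R.
\end{equation}
The next lemma describes the fibers of a semi-conjugacy in terms of these rotations. Part (1) is classical, and part (2) also follows from \cite[Theorem~1.2]{Pak17}.

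\begin{Lem}\label{fibers}
Let $A$ be a semi-conjugacy of degree $a$ from $R$ to $f$.
\begin{enumerate}[(1)]
\item Near $\infty$ we have $\beta_f\circ A=\varepsilon\beta_R^a$ for some $\varepsilon\in\C^\times$. For large $|z|$, the fiber of $A$ through $z$ is $\{\sigma_\zeta(z):\zeta^a=1\}$.
\item If $B$ is a semi-conjugacy from $R$ to some polynomial and $a\mid\deg B$, then $B=P\circ A$ for a polynomial $P$.
\item If $d^2\equiv d\pmod a$, then for all $x\in\C$ and $n\geq1$,
$$R\big(A^{-1}(f^{\circ n}(x))\big)=R^{\circ(n+1)}\big(A^{-1}(x)\big).$$
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The germ $h=\beta_f\circ A\circ\beta_R^{-1}$ has a pole of order $a$ at $\infty$ and satisfies $h(w^d)=h(w)^d$. Suppose that $h(w)=\varepsilon w^a(1+\delta w^{-k}+\cdots)$ with $\delta\neq0$ and $k\geq1$. Then $w^{ad-k}$ occurs in $h(w)^d$ but not in $h(w^d)$, which is impossible. So $h(w)=\varepsilon w^a$. Thus $A$ takes the value $A(z)$ at the $a$ points $\sigma_\zeta(z)$ with $\zeta^a=1$, and these fill the fiber.

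For the other two parts, note that a symmetric polynomial in the roots $u$ of $A(u)=x$, listed with multiplicity, is a polynomial in $x$.

(2) Put $P(x)=\frac1a\sum_{A(u)=x}B(u)$. By (1), $B$ is constant on the fibers of $A$ near $\infty$. Hence $P\circ A=B$.

(3) Consider the two elements
$$\prod_{A(w)=f^{\circ n}(x)}\big(T-R(w)\big)\quad\text{and}\quad\prod_{A(u)=x}\big(T-R^{\circ(n+1)}(u)\big)$$
of $\C[x,T]$. Take $x=A(z)$ with $|z|$ large, so that $f^{\circ n}(x)=A(R^{\circ n}(z))$, and put $y=R^{\circ(n+1)}(z)$. By (1) and \eqref{rot}, their roots in $T$ are $\sigma_{\zeta^d}(y)$ and $\sigma_{\zeta^{d^{n+1}}}(y)$ respectively, where $\zeta^a=1$. These agree because $d^{n+1}\equiv d\pmod a$. The two products are therefore equal for infinitely many $x$, hence for all $x$.
\end{proof}

For an integer $a\geq1$, let $\nu(a)$ be the largest divisor of $a$ that is coprime to $d$. It is unchanged when $d$ is replaced by a power of $d$.

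\begin{Lem}\label{swap}
Let $A$ and $B$ be semi-conjugacies from $R$ to $f$ and to $g$, with $\nu(\deg A)=\nu(\deg B)$. Then \eqref{PQ} holds for some $N\geq1$ and polynomials $P,Q$, which moreover satisfy $P\circ f=g\circ P$ and $Q\circ g=f\circ Q$.
\end{Lem}
\begin{proof}
Replacing $B$ by $B\circ R^{\circ k}$ with $k$ large, we may assume that $\deg A\mid\deg B$. Choose $N\geq1$ with $\deg B\mid d^N\deg A$. By Lemma~\ref{fibers}~(2), we can write $B=P\circ A$ and $A\circ R^{\circ N}=Q\circ B$. Then
$$f^{\circ N}\circ A=Q\circ P\circ A\quad\text{and}\quad g^{\circ N}\circ B=P\circ A\circ R^{\circ N}=P\circ Q\circ B.$$
Likewise $P\circ f\circ A=B\circ R=g\circ P\circ A$ and $Q\circ g\circ B=A\circ R^{\circ(N+1)}=f\circ Q\circ B$. Now cancel the surjective maps $A$ and $B$ on the right.
\end{proof}

\section{Isospectral polynomials}\label{Siso}
In \S\S~\ref{Sprod}--\ref{Sproof}, the polynomials $f$ and $g$ are as in Theorem~\ref{pair}. Conjugating either of them affects neither the hypothesis nor the conclusion, so we take both to be monic. Let $(c_i)_{i\in I}$ and $(c_j)_{j\in J}$ be the wandering critical points of $f$ and of $g$, listed with multiplicity. We number them so that $I\sqcup J=\{1,\dots,r\}$ and $1\in I$. Empty products are equal to $1$.

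\subsection{The product of the multipliers}\label{Sprod}
Isospectrality enters the proof only through the following lemma.

\begin{Lem}\label{product}
As $n$ runs over $\Z_{>0}$, the non-zero number
$$\rho_n=\frac{\prod_{i\in I}(f^{\circ n}(c_i)-c_i)}{\prod_{j\in J}(g^{\circ n}(c_j)-c_j)}$$
takes only finitely many values.
\end{Lem}
\begin{proof}
Write $f^{\circ n}(z)-z=u_n(z)v_n(z)$ with $u_n,v_n$ monic, where $u_n$ collects the roots of multiplier $0$. These roots are simple and lie in the cycles of the periodic critical points. Hence only finitely many polynomials $u_n$ occur.

At a root of $v_n$, the map $f$ is locally invertible, and it commutes with $f^{\circ n}$. So $f$ permutes the roots of $v_n$ and preserves their multiplicities. Let $\Lambda_n\neq0$ be the product of the non-zero members of $S_n(f)$. The chain rule and the factorization $f'(z)=d\prod_c(z-c)$ give
$$\Lambda_n=\Big(\prod_{v_n(z)=0}f'(z)\Big)^n=\Big(\pm d^{\,d^n-\deg u_n}\prod_{f'(c)=0}v_n(c)\Big)^n.$$
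Let $c$ be a critical point. If $u_n(c)=0$, then differentiating $u_nv_n$ at $c$ gives $v_n(c)=-1/u_n'(c)$. Otherwise $v_n(c)=(f^{\circ n}(c)-c)/u_n(c)$, and the numerator takes finitely many values unless $c$ is wandering. Therefore
$$\Lambda_n=\Big(\kappa_n\,d^{\,d^n}\prod_{i\in I}(f^{\circ n}(c_i)-c_i)\Big)^n,$$
where $\kappa_n$ ranges over a finite subset of $\C^\times$.

The same formula holds for $g$, with the same $\Lambda_n$ and with constants $\kappa_n'$. So $\rho_n\kappa_n/\kappa_n'$ is a root of unity. It lies in the field generated over $\Q$ by the coefficients of $f$ and $g$, the points $c_1,\dots,c_r$, and all the $\kappa_n,\kappa_n'$. This field is finitely generated, so it contains only finitely many roots of unity.
\end{proof}

\begin{Eg}
Here is how the lemma detects a Ritt move. Take the pair $z^2(z^3+1)$ and $z^2(z+1)^3$ studied in \cite[\S~4.3]{Zha25}. Let $c^3=-2/5$, and let $x$ be the $n$-th iterate of $c$ under the first map. For even $n$, one finds $\rho_n=(x-c)^3/(x^3-c^3)$. Viewed as polynomials in $x$, the numerator and denominator have different zeros. So $\rho_n$ takes infinitely many values, and the two maps are not isospectral.
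\end{Eg}

\subsection{The closure of the critical orbit}\label{Sclosure}
Put $f_l=f$ for $l\in I$ and $f_l=g$ for $l\in J$. Let $F=(f_1,\dots,f_r):\A^r\to\A^r$ and $p=(c_1,\dots,c_r)$. Let $Y$ be the Zariski closure of $\{F^{\circ n}(p):n\geq1\}$. By Lemma~\ref{product}, $Y$ lies in a finite union of hypersurfaces $\prod_I(x_i-c_i)=\rho\prod_J(x_j-c_j)$ with $\rho\neq0$. Hence every $x\in Y$ satisfies
\begin{equation}\label{zeros}
x_i=c_i\text{ for some }i\in I\quad\Longleftrightarrow\quad x_j=c_j\text{ for some }j\in J.
\end{equation}
This property passes to a curve.

\begin{Lem}\label{curve}
Let $X\subseteq Y$ be a closed irreducible subvariety on which no coordinate is constant, with $F^{\circ M}(X)=X$ for some $M\geq1$. Let $L$ be the set of indices $l$ such that $x_l$ is algebraic over $\C(x_1)$ in the function field of $X$. Let $\pi:X\to\A^L$ be the projection, and let $\Gamma$ be the closure of $\pi(X)$. Then $\Gamma$ is an irreducible curve, invariant under $(f_l^{\circ M})_{l\in L}$, and every $q\in\Gamma$ satisfies
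$$q_i=c_i\text{ for some }i\in I\cap L\quad\Longleftrightarrow\quad q_j=c_j\text{ for some }j\in J\cap L.$$
\end{Lem}
\begin{proof}
By the choice of $L$, the variety $\Gamma$ is an irreducible curve. The finite morphism $G=(f_l^{\circ M})_{l\in L}$ maps it into itself, hence onto itself.

For each $l\notin L$, the map $(\pi,x_l):X\to\Gamma\times\A^1$ is dominant. Choose a dense open set $U\subseteq X$ on which the non-empty fibers of all these maps have dimension $\dim X-2$. A non-empty fiber of $\pi|_U$ has dimension $\dim X-1$. So it contains a point whose coordinates $x_l$, $l\notin L$, avoid any prescribed finite set.

Suppose that $q\in\Gamma$ and $q_i=c_i$, with $i\in I\cap L$. For each $n$, choose $q^{(n)}\in\Gamma$ with $G^{\circ n}(q^{(n)})=q$. These points are distinct, because $c_i$ is not periodic. Since $\pi(U)$ is cofinite in $\Gamma$, it contains some $q^{(n)}$. By the previous paragraph, there is $\xi\in U$ above $q^{(n)}$ such that $x=F^{\circ nM}(\xi)$ has $x_l\neq c_l$ for all $l\notin L$. Now $x\in Y$ and $\pi(x)=q$. By \eqref{zeros}, we have $x_j=c_j$ for some $j\in J$, and this $j$ must belong to $L$. The converse is proved in the same way.
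\end{proof}

\subsection{Proof of Theorem~\ref{pair}}\label{Sproof}
The morphism $F$ is finite and $F(Y)\subseteq Y$. So $F$ maps each irreducible component of $Y$ of maximal dimension onto such a component, and one of them, say $X_0$, is periodic. It contains some $F^{\circ n_0}(p)$, because the orbit is dense in $Y$. Let $M\geq n_0$ be a multiple of its period, and put $X=F^{\circ(M-n_0)}(X_0)$. Then
\begin{equation}\label{orbit}
F^{\circ M}(X)=X\quad\text{and}\quad F^{\circ nM}(p)\in X\text{ for all }n\geq1.
\end{equation}
No coordinate is constant on $X$, since every $c_l$ is wandering.

Let $L$ and $\Gamma$ be given by Lemma~\ref{curve}. By Lemma~\ref{param}, there are a polynomial $R$ of degree $D=d^M$ and semi-conjugacies $A_l$ from $R$ to $f_l^{\circ M}$, for $l\in L$, which together map $\C$ onto $\Gamma$. Put $a_l=\deg A_l$. The powers of $D$ are eventually periodic modulo $\prod_la_l$. So, after replacing $M$ by a multiple and $R$ by the corresponding iterate, we may assume that $D^2\equiv D\pmod{a_l}$ for all $l\in L$. By \eqref{orbit}, there are distinct points $z_1,z_2,\ldots\in\C$ with
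$$A_l(z_n)=f_l^{\circ nM}(c_l)\quad\text{for all }l\in L.$$

\medskip
\textbf{Claim:} For each $i\in I\cap L$ there is $j\in J\cap L$ with $a_i\mid Da_j$. The same holds with $I$ and $J$ exchanged.

\medskip
Let $n\geq1$, and let $w$ be any point with $A_i(w)=A_i(z_n)$. By Lemma~\ref{fibers}~(3), there is $u$ with $A_i(u)=c_i$ and $R(w)=R^{\circ(n+1)}(u)$. By Lemma~\ref{curve}, we have $A_j(u)=c_j$ for some $j\in J\cap L$. For this $j$,
$$A_j(R(w))=f_j^{\circ(n+1)M}(c_j)=A_j(R(z_n)).$$
Thus the polynomial
$$\prod_{j\in J\cap L}\big(A_j(R(w))-A_j(R(z))\big)$$
vanishes at every point $(z,w)$ of the plane curve $A_i(w)=A_i(z)$ for which $z\in\{z_1,z_2,\dots\}$. Each irreducible component of this curve projects onto the $z$-axis, so it contains infinitely many such points. Hence the polynomial vanishes on the whole curve.

Now take $|z|$ large and $w=\sigma_\zeta(z)$, where $\zeta$ has order exactly $a_i$. By Lemma~\ref{fibers}~(1), the point $(z,w)$ is on the curve. So for some $j\in J\cap L$, the points $z$ and $\sigma_\zeta(z)$ lie in one fiber of $A_j\circ R$, which is a semi-conjugacy of degree $Da_j$. Lemma~\ref{fibers}~(1) then gives $\zeta^{Da_j}=1$, that is, $a_i\mid Da_j$. The argument is symmetric in $I$ and $J$, so the Claim is proved.

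\medskip
As $1\in I\cap L$, the Claim shows that $J\cap L$ is non-empty and that
$$\max_{i\in I\cap L}\nu(a_i)=\max_{j\in J\cap L}\nu(a_j).$$
Choose $i$ and $j$ attaining these maxima. Lemma~\ref{swap}, applied to the semi-conjugacies $A_i$ and $A_j$ from $R$ to $f^{\circ M}$ and to $g^{\circ M}$, gives \eqref{PQ}.\qed

\subsection{Families of isospectral pairs}\label{Sfamily}
We need two routine facts, the first of which is well known.

\begin{Lem}\label{closed}
\leavevmode
\begin{enumerate}[(1)]
\item The PCF polynomials of degree $d$ form countably many conjugacy classes.
\item For fixed $N$, the pairs $(f,g)$ satisfying \eqref{PQ} for some polynomials $P,Q$ form a Zariski closed subset $E_N$ of $\Poly^d(\C)^2$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The monic centered polynomials of degree $d$ with bounded critical orbits form a bounded set \cite[Corollary~3.7]{BH88}. So for $m>n$, those with $f^{\circ m}(c)=f^{\circ n}(c)$ at every critical point $c$ form a bounded affine algebraic set, which must be finite. Every PCF polynomial is conjugate to a member of one of these sets.

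(2) The set $E_N$ is constructible by Chevalley's theorem, so it is enough to show that it is closed in the complex topology. Let $(f_k,g_k)\in E_N$ converge in $\Poly^d(\C)^2$, and let $P_k,Q_k$ be the corresponding factors. Their degrees divide $d^N$, and $P_k\circ f_k^{\circ N}=g_k^{\circ N}\circ P_k$. Comparing leading terms shows that the leading coefficient of $P_k$ is bounded. Let $y_k$ be a fixed point of $g_k$. By the same identity, the roots of $P_k-y_k$ have finite $f_k$-orbits. The filled Julia sets of $f_k$ and $g_k$ stay in a fixed disc, so $y_k$ and these roots are bounded. Hence the coefficients of $P_k$ are bounded, and by symmetry so are those of $Q_k$. Along a subsequence, \eqref{PQ} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{family} and~\ref{zhang}]
The map $C\to\MPoly^d$ induced by $\phi_1$ has finite fibers. By Lemma~\ref{closed}~(1), $\phi_1(t)$ is PCF for only countably many $t$. By Theorem~\ref{pair}, the Zariski closed sets $\{t:(\phi_1(t),\phi_2(t))\in E_N\}$, $N\geq1$, therefore cover all but countably many points of $C(\C)$. One of them is infinite, and so it equals $C(\C)$. This proves Theorem~\ref{family}. In particular, alternative (1) of Theorem~\ref{zhang} holds for every $t$.
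\end{proof}

\section{Further results and a problem}\label{Sfurther}
\subsection{Generic injectivity}
We use a theorem of Engstrom \cite{Eng41}; see also \cite[Theorem~2.3]{Pak17}. It says that if $Q\circ P=Q'\circ P'$ for non-constant complex polynomials, then $P$ and $P'$ have a common compositional right factor of degree $\gcd(\deg P,\deg P')$.

\begin{proof}[Proof of Corollary~\ref{geninj}]
Let $f=z^d+b_{d-2}z^{d-2}+\cdots+b_0$, with all $b_k\neq0$. Assume that $f$ is not PCF and is not a composition of polynomials of smaller degree. By Lemma~\ref{closed}~(1) and a count of parameters, these conditions hold outside a countable union of proper subvarieties. Let $g$ be isospectral to $f$. We show that $g$ is conjugate to $f$.

Take $N,P,Q$ as in \eqref{PQ}. If $\deg P>1$, then $\gcd(\deg P,d)>1$. Since $f$ is indecomposable, Engstrom's theorem gives $P=P_1\circ f$, and then $f^{\circ(N-1)}=Q\circ P_1$. By induction, $P=\mu\circ f^{\circ k}$ and $Q=f^{\circ(N-k)}\circ\mu^{-1}$ with $\mu$ affine. After conjugating $g$, we may thus assume that $g^{\circ N}=f^{\circ N}$.

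Now $f$ and $g$ are semi-conjugacies from $f^{\circ N}$ to itself, and $\beta_f$ is a B\"ottcher coordinate of $f^{\circ N}$. Lemma~\ref{fibers} gives $g=\lambda\circ f$ with $\lambda$ affine, and $\beta_f\circ g=\varepsilon\beta_f^d$. Hence $\beta_f\circ\lambda=\varepsilon\beta_f$. With the convention $b_{-1}=0$, we may take
$$\beta_f(z)=z+\frac{b_{d-2}}{d}z^{-1}+\frac{b_{d-3}}{d}z^{-2}+O(z^{-3}).$$
It follows that $\lambda(z)=\varepsilon z$ and $\varepsilon^2=1$, and that $\varepsilon^3=1$ if $d\geq3$. So either $g=f$, or $d=2$ and $g(z)=-f(z)=-f(-z)$. In both cases $g$ is conjugate to $f$.

The fiber of $\tilde\tau_d$ through a very general point is therefore a single point. In characteristic zero, this makes $\tilde\tau_d$ birational onto the closure of its image, and the corollary follows.
\end{proof}

\subsection{Removing the iterate}
Here we quote three published results. In the first two, $h$ is a polynomial of degree at least $2$ that is conjugate neither to a power map nor to plus or minus a Chebyshev polynomial. This holds whenever $h$ is not PCF.
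\begin{enumerate}[(a)]
\item An irreducible $(h,h)$-invariant curve in $\A^2$, other than a horizontal or vertical line, has the form $y=T(x)$ or $x=T(y)$ for a polynomial $T$ commuting with $h$ (Medvedev and Scanlon \cite{MS14}; see also \cite[\S~1]{Pak17}).
\item A polynomial of degree at least $2$ that commutes with $h$ has an iterate in common with $h$ (Ritt \cite{Rit23}).
\item If two polynomials of degree at least $2$ admit semi-conjugacies in both directions, then they are equivalent (Pakovich \cite[Theorem~1.5]{Pak17}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{equiv}]
Take $X$ and $M$ as in \eqref{orbit}, and apply Lemma~\ref{curve} to $F(X)$ instead of $X$. By Lemma~\ref{param}, the coordinate $x_1$ takes the value $c_1$ on the resulting curve. So there is $j\in J$ such that the closure $Z$ of the image of $F(X)$ under $(x_1,x_j)$ is an irreducible curve through $(c_1,c_j)$.

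The curve $Z$ is invariant under $(f,g)^{\circ M}$, so it contains the infinite set
$$O=\{(f,g)^{\circ nM}(c_1,c_j):n\geq1\}.$$
By \eqref{orbit}, it also contains $(f,g)(O)$. As $O$ is Zariski dense in $Z$, the curve $Z$ is invariant under $(f,g)$ itself. Lemma~\ref{param} now gives a polynomial $R$ and semi-conjugacies $A$ and $B$ from $R$ to $f$ and to $g$.

Let $N,P,Q$ be given by Theorem~\ref{pair}. Since $Q\circ g^{\circ N}=f^{\circ N}\circ Q$, the curve parametrized by $(A,Q\circ B)$ is invariant under $(f^{\circ N},f^{\circ N})$. By (a) and (b), either $Q\circ B=T\circ A$ or $A=T\circ Q\circ B$, with $\nu(\deg T)=1$. As $\nu(\deg Q)=1$, we get $\nu(\deg A)=\nu(\deg B)$. Lemma~\ref{swap} provides semi-conjugacies between $f$ and $g$ in both directions, and (c) gives $f\sim g$.
\end{proof}

When $f$ and $g$ are both PCF, the products in Lemma~\ref{product} are empty and our method gives no information about the single pair. For polynomials, the following case of Pakovich's question is the one left open here.

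\begin{Que}
Are isospectral PCF polynomials always equivalent?
\end{Que}

\end{document}
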